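\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\II}{{\mathcal I}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Roman{main}}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}

\title[The generalized Besicovitch $1/2$-conjecture]{Counterexamples to the generalized Besicovitch $\frac12$-conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Besicovitch's $\frac12$-conjecture and its generalizations predict that a set of finite $\HH^d$-measure is $d$-rectifiable if its lower density exceeds $\frac12$ almost everywhere. We show that this is false in Euclidean $\R^n$ for all $2\le d<n$, and that for $d=1$ it is false in a finite-dimensional space with a smooth, uniformly convex norm. For large $d$ we find purely unrectifiable Euclidean sets with lower density above $0.7$, a value known to force rectifiability for planar sets of finite length. The original case, with $d=1$ and the Euclidean norm, remains open.
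\end{abstract}

\maketitle

\section{Introduction}

A subset $E$ of a metric space $X$ is {\it $d$-rectifiable} if countably many Lipschitz images of subsets of $\R^d$ cover $\HH^d$-almost all of it. It is {\it purely $d$-unrectifiable} if it meets every such image in an $\HH^d$-null set. Its lower density at $x$ is
\[
\Theta^d_*(E,x)=\liminf_{r\to0}\frac{\HH^d(E\cap B(x,r))}{\omega_d\,r^d},
\]
where $\omega_d$ is the volume of the unit ball of $\R^d$, and the Hausdorff measure $\HH^d$ is defined with the gauge $\omega_d(\diam S/2)^d$.

This paper is about how closely a measure has to resemble Lebesgue measure on a $d$-plane in order to be rectifiable. For a general Radon measure, the resemblance must improve at small scales. Preiss' theorem \cite{Pr} asks that the density exist. The theorem of Azzam, Tolsa and Toro \cite{ATT} asks, for a pointwise doubling measure, that the transport distances to flat measures be square summable over the scales, and it is not enough that they tend to zero. For Hausdorff measure, whose upper density is automatically at most one, a fixed amount of resemblance suffices, and the problem is to find how much. Following Preiss and Ti\v{s}er \cite{PT}, let $\sigma_d(X)$ be the infimum of those $\sigma$ for which every Borel set $E\subset X$ with
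\[
\HH^d(E)<\infty\quad\mbox{ and }\quad\Theta^d_*(E,x)>\sigma\ \mbox{ for $\HH^d$-a.e. $x\in E$}
\]
is $d$-rectifiable.

In 1928 Besicovitch \cite{Be28} proved that $\sigma_1(\R^2)<1$ and conjectured that $\sigma_1(\R^2)=\frac12$. He later obtained the upper bound $\frac34$ \cite{Be38}, and one of his examples, analyzed by Dickinson \cite{Di}, gives the lower bound $\frac12$. Preiss and Ti\v{s}er showed that $\sigma_1(X)<0.732$ for every metric space $X$. De Lellis, Glaudo, Massaccesi and Vittone \cite{DGMV} proved that
\begin{equation}\label{e:07}
\sigma_1(\R^2)\le 0.7,
\end{equation}
and that $\sigma_1(X)<0.727$ in general, a bound found earlier by Schechter. Farag \cite{Fa} verified the conjecture under a flatness assumption. In higher dimensions, the inequality $\sigma_d(\R^n)<1$ goes back to Marstrand \cite{Mar} and Mattila \cite{Mat75}, and Capdevila \cite{Ca} has recently extended Besicovitch's example to show that $\sigma_d(\R^n)\ge\frac12$ for all $d<n$.

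The generalized $\frac12$-problem asks whether $\sigma_d(X)\le\frac12$ for other $d$ and $X$; see \cite{PT,Ri,DGMV,Ca}. Rigot \cite{Ri} showed that this fails for certain Carnot groups, with $d$ equal to the homogeneous dimension. Bate \cite{Ba} constructed, for $d\geq 2$, purely $d$-unrectifiable metric spaces with density one. These examples do not address the two classical settings: Euclidean spaces, and one-dimensional sets in metric spaces. We give counterexamples in both.

\begin{main}\label{thmi}
There are an absolute constant $c>0$ and a compact set $K\subset\R^2$ with the following property. For every $d\ge2$, the set $E=K\times\R^{d-1}\subset\R^{d+1}$ has locally finite $\HH^d$-measure, is purely $d$-unrectifiable, and satisfies
\[
\HH^d(E\cap B(x,r))\ge\bigl(\tfrac12+c\bigr)\,\omega_d\,r^d\quad\mbox{ for all $x\in E$ and $0<r\le\tfrac12$.}
\]
In particular, $\sigma_d(\R^n)\ge\frac12+c$ whenever $2\le d<n$.
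\end{main}

For the last assertion one takes the compact set $K\times[0,1]^{d-1}$. Thus the conjecture already fails for two-dimensional sets in $\R^3$.

The mechanism behind Theorem \ref{thmi} gives no gain when $d=1$. A different one does, if we may choose the norm. We write $\ell_p^N$ for $\R^N$ with the $p$-norm.

\begin{main}\label{thmii}
There are $N$ and $p_0<\infty$ such that, for every $p\in[p_0,\infty]$, the space $\ell_p^N$ contains a compact, purely $1$-unrectifiable set $E$ with $0<\HH^1(E)<\infty$ and
\[
\HH^1(E\cap B(x,r))\ge\bigl(\tfrac12+10^{-6}\bigr)\,2r\quad\mbox{ for all $x\in E$ and $0<r\le\tfrac12$.}
\]
Here balls and $\HH^1$ refer to the norm of $\ell_p^N$. In particular, $\sigma_1(\ell^N_p)>\frac12$.
\end{main}

The upper bounds of Besicovitch and of Preiss and Ti\v{s}er hold in every metric space. By Theorem \ref{thmii}, no argument of that generality can reach $\frac12$, and neither can one that applies to all smooth, uniformly convex norms in finite dimensions. We do not decide whether $\sigma_1(\R^n)=\frac12$ for the Euclidean norm.

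In these two theorems the gain over $\frac12$ is small. For large $d$ it is substantial.

\begin{main}\label{thmiii}
For all sufficiently large $d$ we have $\sigma_d(\R^{d+15})\ge0.702$.
\end{main}

In view of \eqref{e:07}, the Euclidean threshold therefore depends on the dimensions, whatever the value of $\sigma_1(\R^2)$ turns out to be.

As in \cite{Ri,Ba}, we bound densities from below by comparing the mass of a ball with the largest mass of a set of given diameter. Bate's example is also built from a purely $1$-unrectifiable space, and the Cantor set in the proof of Theorem \ref{thmiii} is an $\ell_2$ analogue of his dyadic space. We also use three familiar devices. Lemma \ref{l:iso} follows the proof of the Brunn--Minkowski inequality by monotone transport (see \cite{Ga}). Lemma \ref{l:embed} is a variant of the almost isometric embedding of snowflakes into $\ell_\infty^N$ from \cite{HM}. Lemma \ref{l:tensor} is a tensorization argument of the kind found in \cite{Mau}.

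\section{Notation}

The notation $A\lesssim B$, or $A=O(B)$, means that $|A|\le CB$ with $C$ absolute. In particular $C$ does not depend on $d$. If $A\lesssim B$ and $B\lesssim A$, we write $A\approx B$. Balls are closed. Lebesgue measure on $\R^k$ is $\LL^k$, and $|S|=\LL^1(S)$ for $S\subset\R$. We identify $\R^2$ with $\C$.

A measure $\nu$ is {\it $1$-AD-regular} if $\nu(B(x,r))/r$ is bounded above and below by positive constants for $x$ in its support and $0<r\le1$. A {\it chain} from $x$ to $y$ in a metric space $(X,\rho)$ is a finite sequence $x=x_0,\dots,x_m=y$, and its {\it steps} are the numbers $\rho(x_{i-1},x_i)$. The space is {\it uniformly disconnected}, with constant $L$, if for all $x\ne y$ every chain from $x$ to $y$ has a step of size at least $\rho(x,y)/L$. This property passes to bi-Lipschitz images and to closures.

\section{Preliminaries}

The first lemma allows us to work with a convenient measure in place of $\HH^d$.

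\begin{lemma}\label{l:reduce}
Let $\nu$ be a $1$-AD-regular measure whose support $K\subset\R^m$ is compact and uniformly disconnected. Let $k\ge0$, $d=k+1$, $E=K\times\R^k$ and $\mu=\nu\times\LL^k$, and fix any norm on $\R^{m+k}$. Then $\HH^d|_E$ is comparable to $\mu$, and $E$ is purely $d$-unrectifiable. Moreover, if
\[
\mu(S)\le A\,\omega_d\,(\diam S/2)^d\quad\mbox{ for all compact $S$ with $\diam S\le1$,}
\]
then $\HH^d(E\cap B)\ge\mu(B)/A$ for every ball $B$.
\end{lemma}

\begin{proof}
For $x\in E$ and $r\le1$, $\mu(B(x,r))$ is comparable to $r^d$. So $\HH^d|_E$ is comparable to $\mu$ by \cite[Theorem 6.9]{Mat95}. The last assertion follows by summing the hypothesis over a covering of $E\cap B$.

Pure unrectifiability does not depend on the norm, so we may use the Euclidean one. Suppose that $E$ has a rectifiable subset of positive measure. Then, for some $x\in E$, the restrictions of $\HH^d$ to $(E-x)/r$ converge weakly as $r\to0$ to $\HH^d|_V$, where $V$ is a $d$-dimensional subspace \cite[Chapter 16]{Mat95}. Since $d>k$, some $v\in V$ has a nonzero component $v'$ in $\R^m$. Given an integer $J$, for small $r$ there are points of $E$ within $r/J$ of each of the points $x+irv/J$, $0\le i\le J$. Their components in $\R^m$ form a chain in $K$ with steps at most $r(|v'|+2)/J$, whose ends are at least $r(|v'|-2/J)$ apart. For large $J$ this is impossible.
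\end{proof}

\begin{lemma}\label{l:slice}
Let $k\ge1$, and let $S\subset\R^m\times\R^k$ be compact, with Euclidean diameter at most $2r$. Put $S_x=\{z:(x,z)\in S\}$ and
\[
f_S(x)=\frac{\LL^k(S_x)}{\omega_k\,r^k},\qquad w(h)=\Bigl(1-\frac{h^2}{4r^2}\Bigr)_+^{k/2}.
\]
Then $f_S(x)f_S(y)\le w(|x-y|)^2$ for all $x,y\in\R^m$. In particular $f_S\le1$.
\end{lemma}

\begin{proof}
We may assume that $S_x$ and $S_y$ are nonempty. The set $S_x-S_y$ lies in the ball about $0$ of radius $(4r^2-|x-y|^2)^{1/2}$. The Brunn--Minkowski inequality gives
\[
f_S(x)^{1/k}+f_S(y)^{1/k}\le 2\,w(|x-y|)^{1/k},
\]
and the inequality between the arithmetic and geometric means finishes the proof.
\end{proof}

The sets in Theorems \ref{thmi} and \ref{thmii} are parametrized by the same system of intervals. Fix $0<\delta\le10^{-4}$. Let $\II$ consist of the open intervals
\[
\bigl(\tfrac12(1+\delta)^{-j-1},\ \tfrac12(1+\delta)^{-j}\bigr),\qquad j\ge0,
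\]
and their reflections about $\frac12$. Each $I\in\II$ is at distance $|I|/\delta$ from $\{0,1\}$. We denote its midpoint by $c_I$. We write $\tau(s)=\min\{s,1-s\}$, and $\ell(s)=|I|$ for $s\in I\in\II$. Then
\begin{equation}\label{e:ell}
\ell(s)\le\delta\,\tau(s)\le(1+\delta)\,\ell(s),\qquad \ell(t)\le(1+\delta)\,\ell(s)+\delta\,|s-t|.
\end{equation}
Two points $s\in I$ and $t\in I'$, with $I,I'\in\II$, are {\it separated} if $I\ne I'$. In that case we put $\Delta=|c_I-c_{I'}|$. Since the lengths of adjacent intervals have ratio at most $1+\delta$,
\begin{equation}\label{e:Delta}
\Delta\ge\tfrac12(\ell(s)+\ell(t)),\qquad \Delta\ge(1-\delta)\,\ell(s),\qquad \Delta\ge\tfrac12|s-t|.
\end{equation}

For an open interval $Q$, let $h_Q$ be the increasing affine map from $(0,1)$ onto $Q$. We define {\it cells} inductively: $(0,1)$ is a cell, and each cell $Q$ has as children the cells $h_Q(I)$, $I\in\II$. Let $T$ be the set of points that belong to a cell of every generation. It omits only countably many points of $(0,1)$. A metric $\rho$ on $T$ is {\it self-similar} if
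\[
\rho(h_Q(s),h_Q(t))=|Q|\,\rho(s,t)\quad\mbox{ for all cells $Q$ and all $s,t\in T$.}
\]
Any two distinct points of $T$ become separated when the smallest cell containing them is rescaled to $(0,1)$.

\begin{lemma}\label{l:cells}
Let $\rho$ be a self-similar metric on $T$, let $D$ be a continuous function on $[0,1]^2$, and let $b,c_0>0$. Suppose that:
\begin{enumerate}
\item[(a)] $\rho(s,t)\le D(s,t)+\frac1{10}(\ell(s)+\ell(t))$ and $D(s,t)\le\frac{11}{10}|s-t|$ for all $s,t\in T$;
\item[(b)] $\rho(s,t)\ge c_0\,(|s-t|+\ell(s))$ for all separated $s,t\in T$;
\item[(c)] $|\{t:\tau(t)\le r,\ D(s,t)\le r\}|\ge(1-b)\,r$ whenever $0<r\le\frac12$ and $\tau(s)\le\frac23r$.
\end{enumerate}
Then $(T,\rho)$ is uniformly disconnected, and
\begin{equation}\label{e:balls}
(1-b-\delta)\,r\le|\{t\in T:\rho(s,t)\le r\}|\le 2r/c_0\quad\mbox{ for $s\in T$ and $0<r\le\tfrac12$.}
\end{equation}
\end{lemma}

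\begin{proof}
By (b) and self-similarity, $\rho(s,t)\ge c_0|s-t|$ for all $s,t\in T$. This gives the upper bound in \eqref{e:balls}.

For the lower bound, rescale the smallest cell $Q\ni s$ with $|Q|\ge2r$ to $(0,1)$. So we may assume that $\ell(s)<2r\le1$. If $\tau(s)\ge r/2$, then by (a) and \eqref{e:ell} every $t\in T$ with $|t-s|<r/2$ satisfies
\[
\rho(s,t)\le\tfrac{11}{20}r+\tfrac1{10}(4+3\delta)r\le r,
\]
and these points have measure $r$. If $\tau(s)<r/2$, apply (c) with $(1-\delta)r$ in place of $r$. The points $t\in T$ obtained in this way have $\ell(s)+\ell(t)\le2\delta r$, and so $\rho(s,t)\le r$ by (a). This proves \eqref{e:balls}.

Next, let $e$ be an endpoint of a cell $Q$. We claim that
\begin{equation}\label{e:cut}
\rho(s',t')\ge c_0|Q|\quad\mbox{ whenever $s',t'\in T$ and $s'<e<t'$.}
\end{equation}
If $Q\subset(s',t')$, this is clear. Otherwise $Q$ contains exactly one of the two points, and we apply (b) in the smallest cell containing both.

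Given $s<t$ in $T$, let $R$ be the smallest cell containing them, and let $Q$ be a longest child of $R$ that meets $[s,t]$. Then $Q$ has an endpoint in $(s,t)$. Applying \eqref{e:ell} in $R$ near the midpoint of $[s,t]$, we get $|Q|\ge\delta(t-s)/3$. Hence $\rho(s,t)\le4|Q|/\delta$ by (a). By \eqref{e:cut}, every chain from $s$ to $t$ has a step of size at least $c_0\delta\rho(s,t)/4$.
\end{proof}

\section{Outline of proof}

The value $\frac12$ comes from gaps: a small ball centered at the edge of a gap sees half of a plane. We do not try to put more mass in such balls. Instead we lower the largest mass of a set of given diameter. By Lemma \ref{l:reduce}, this raises the Hausdorff measure.

In Theorem \ref{thmi}, every end of $K$ is a logarithmic spiral $s\mapsto se^{i\theta\log s}$ with $\theta$ small, carrying the measure $ds$. A ball of radius $r$ then has mass at least $r$, up to a relative error of order $e^{-1/\theta}$. On the other hand, the spiral expands distances by a relative amount of order $\theta^2$, except for pairs with one point very close to the tip. When $d=1$, the diameter of a set may be decided by a single exceptional pair. When $d\ge2$, the diameter of a subset of $K\times\R^{d-1}$ constrains a whole family of pairs of slices, and a fixed proportion of these are not exceptional. The resulting gain of order $\theta^2$ beats the loss $e^{-1/\theta}$. This is carried out in Sections \ref{s:spiral} and \ref{s:end}.

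In Theorem \ref{thmii}, an end is a half-line on which the distance from $x$ to $y\gg x$ is about $y$. We perturb it so that every $y$ is at distance nearly $(1+\gamma)y$ from some points $x$ near the tip. This increases the diameter of initial segments by a factor of nearly $1+\gamma$. Different $y$ use different $x$, so at a given radius each $x$ sees only one bump of the perturbation. After the top of that bump the distance from $x$ decreases for a while. For this reason a ball loses only about $\frac{21}{22}\gamma$ of its mass.

In Theorem \ref{thmiii}, integrating over $\R^{d-1}$ for large $d$ replaces balls by Gaussians. On a suitable infinite cube, both sides of the comparison then factor over the coordinates.

\section{The spiral Cantor set}\label{s:spiral}

Let $\kappa\in(0,1)$ be an absolute constant, to be fixed in Section \ref{s:end}. Let $\theta>0$ be small enough, depending only on $\kappa$, and set
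\[
\ve=e^{-1/\theta},\qquad\delta=\ve^2,\qquad a=\kappa^2\theta^2/400.
\]
Note that $\ve/a\to0$ as $\theta\to0$. Define $\psi:[0,1]\to\C$ by $\psi(0)=0$ and
\[
\psi(s)=s\,e^{i\theta\log(2s)}\quad\mbox{for }0<s\le\tfrac12,\qquad\psi(1-s)=1-\psi(s).
\]
Then $\psi'(s)=(1+i\theta)e^{i\theta\log(2\tau(s))}$. So $\psi$ has constant speed $v=\sqrt{1+\theta^2}$, and $|\psi''(s)|\le1/\tau(s)$ for $s\ne\frac12$. On $(0,\frac12]$ we have $s|\log 2s|\le1$ and $s\log^2(2s)\le2e^{-2}$. Therefore
\begin{equation}\label{e:psi}
|\psi(s)-s|\le\theta,\qquad|\re\psi(s)-s|\le e^{-2}\theta^2\qquad\mbox{ for $s\in[0,1]$.}
\end{equation}

For $I\in\II$, let $\zeta_I=\psi'(c_I)/v$. By the contraction principle there is a unique bounded Borel map $\phi:T\to\C$ such that
\begin{equation}\label{e:phi}
\phi(h_I(u))=\psi(c_I)+|I|\,\zeta_I\bigl(\phi(u)-\tfrac12\bigr)\quad\mbox{ for all $I\in\II$ and $u\in T$.}
\end{equation}
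We let $K$ be the closure of $\phi(T)$, and $\nu$ the image under $\phi$ of Lebesgue measure on $T$. We put $\rho(s,t)=|\phi(s)-\phi(t)|$. By \eqref{e:phi} and Lemma \ref{l:expand} below, this is a self-similar metric.

If $s=h_I(u)$, Taylor's formula shows that $\psi(s)$ differs from $\psi(c_I)+v|I|\zeta_I(u-\frac12)$ by at most $\delta|I|$. Comparing with \eqref{e:phi} and using \eqref{e:psi},
\[
|\phi(s)-\psi(s)|\le\ell(s)\,\bigl(\|\phi-\psi\|_\infty+\theta+\theta^2+\delta\bigr).
\]
Since $\ell(s)\le\delta/2$, it follows that
\begin{equation}\label{e:close}
\|\phi-\psi\|_\infty\le\delta,\qquad|\phi(s)-\psi(s)|\le2\theta\,\ell(s).
\end{equation}

Let $s<t$ be points of $T$, and let $Q$ be the smallest cell containing both. We call the pair $(s,t)$ {\it exceptional} if $\dist([s,t],\partial Q)<\kappa\,(t-s)$.

\begin{lemma}\label{l:expand}
For all $s<t$ in $T$ we have $\rho(s,t)\ge(1-\ve)(t-s)$. If $(s,t)$ is not exceptional, then $\rho(s,t)\ge(1+a)(t-s)$. Further, condition {\rm(b)} of Lemma \ref{l:cells} holds with $c_0=\theta^2/6$.
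\end{lemma}

\begin{proof}
After rescaling, we may assume that $s\in I$ and $t\in I'$ are separated. Put $h=t-s$ and $m=\max\{\tau(s),\tau(t)\}$.

Suppose first that $h<\ve m$. The convex hull of $I\cup I'$ has length at most $2\ve m$, and $\tau\ge m/2$ on it. So $\psi'$ varies there by $O(\ve)$. Write $s=h_I(u)$ and $t=h_{I'}(u')$. By \eqref{e:phi} and \eqref{e:Delta},
\[
\overline{\zeta_I}\,(\phi(t)-\phi(s))=v\Delta+|I'|\bigl(\phi(u')-\tfrac12\bigr)-|I|\bigl(\phi(u)-\tfrac12\bigr)+O(\ve\Delta),
\]
whereas $h=\Delta+|I'|(u'-\frac12)-|I|(u-\frac12)$. We take real parts and use \eqref{e:psi}, \eqref{e:close} and $|I|+|I'|\le2\Delta$. Since $\frac12-2e^{-2}>\frac15$, we obtain
\[
\rho(s,t)\ge h+\bigl(v-1-2e^{-2}\theta^2-O(\ve)\bigr)\Delta\ge h+\tfrac15\theta^2\Delta.
\]
By \eqref{e:Delta}, this gives all three assertions.

Suppose now that $h\ge\ve m$. Then $\ell(s),\ell(t)\le\ve h$, and $\rho(s,t)\ge|\psi(t)-\psi(s)|-\ve h$ by \eqref{e:close}. So it suffices to prove that $|\psi(t)-\psi(s)|\ge h$ always, and that
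\begin{equation}\label{e:gain}
|\psi(t)-\psi(s)|^2\ge\bigl(1+\tfrac1{64}\kappa^2\theta^2\bigr)h^2\quad\mbox{ if }\min\{s,1-t\}\ge\kappa h.
\end{equation}
We may assume that $\theta\log(2/\kappa)\le1$.

If $t\le\frac12$, then
\[
|\psi(t)-\psi(s)|^2=h^2+4st\sin^2\bigl(\tfrac\theta2\log\tfrac ts\bigr)\ge h^2.
\]
When $s\ge\kappa h$, we have $t/s\le2/\kappa$ and $\log(t/s)\ge h/t$. Hence the second term is at least $\kappa\theta^2h^2/8$, which gives \eqref{e:gain}. The case $s\ge\frac12$ is symmetric.

If $s<\frac12<t$, then $\psi(t)-\psi(s)=z(s)+z(1-t)$, where $z=\frac12-\psi$. Since $\re z(x)\ge\frac12-x$ for $x\le\frac12$, the real part of this sum is at least $h$. Assume that $s,1-t\ge\kappa h$. Then $s,1-t\ge\kappa/4$, and so $z(s)$ and $z(1-t)$ have nonnegative imaginary parts. By symmetry we may suppose that $\frac12-s\ge h/2$. Then $\log\frac1{2s}\ge h$, and the imaginary part of $z(s)$ is
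\[
s\sin\bigl(\theta\log\tfrac1{2s}\bigr)\ge\kappa\theta h/8.
\]
This proves \eqref{e:gain}.
\end{proof}

\begin{lemma}\label{l:lower}
The set $K$ is uniformly disconnected, the measure $\nu$ is $1$-AD-regular with support $K$, and
\[
\nu(B(x,r))\ge(1-2\ve)\,r\quad\mbox{ for all $x\in K$ and $0<r\le\tfrac12$.}
\]
\end{lemma}

\begin{proof}
We apply Lemma \ref{l:cells} with $D(s,t)=|\psi(s)-\psi(t)|$. Condition (a) follows from \eqref{e:close}, and (b) has just been proved. For $s,t\le\frac12$ we have
\[
D(s,t)\le(1+\ve)\max\{s,t\}.
\]
Indeed, if $\min\{s,t\}\le\ve\max\{s,t\}$, this is the triangle inequality. Otherwise the angle between $\psi(s)$ and $\psi(t)$ is at most $\theta\log(1/\ve)=1<\pi/3$, so that $D(s,t)\le\max\{s,t\}$. Together with the symmetric estimate near $1$, this gives (c) with $b=\ve$. The conclusions of Lemma \ref{l:cells} pass from $\phi(T)$ to its closure.
\end{proof}

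The next lemma says that nested exceptional pairs of comparable size almost share an endpoint.

\begin{lemma}\label{l:exc}
Let $s'<s<t<t'$ be points of $T$ with $t'-s'\le(t-s)/\kappa$. If both $(s,t)$ and $(s',t')$ are exceptional, then
\[
\min\{s-s',\,t'-t\}\le\kappa\,(t-s).
\]
\end{lemma}

\begin{proof}
Let $Q\subset Q'$ be the smallest cells containing the two pairs. If $Q\ne Q'$, then $Q$ lies in a child of $Q'$, and so $\dist(s,\partial Q')\ge(t-s)/\delta\ge2(t'-s')$. This is impossible, since $(s',t')$ is exceptional. Thus $s',t'\in Q$, and $\min\{s-s',t'-t\}\le\dist([s,t],\partial Q)$.
\end{proof}

\section{The end of the proof of Theorem \ref{thmi}}\label{s:end}

Let $k=d-1\ge1$ and $\mu=\nu\times\LL^k$.

\begin{lemma}\label{l:iso}
There are absolute constants $\kappa,c_1\in(0,1)$ such that, if $\theta$ is small enough (independently of $d$), every compact set $S\subset\R^2\times\R^k$ of diameter $2r>0$ satisfies
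\[
\mu(S)\le\frac{\omega_d\,r^d}{(1-\ve)(1+c_1a)}.
\]
\end{lemma}

\begin{proof}
Let $f_S$ and $w$ be as in Lemma \ref{l:slice}. Put $f=f_S\circ\phi$ and
\[
V=\int_Tf(s)\,ds=\frac{\mu(S)}{\omega_kr^k},\qquad W(x)=\int_0^xw(h)\,dh,\qquad V_0=W(\infty)=\frac{\omega_d\,r}{\omega_k}\approx\frac r{\sqrt k}.
\]
We have to show that $V_0\ge(1-\ve)(1+c_1a)V$. We may assume that $V\ge\frac9{10}V_0$ and $\ve\le\frac1{10}$.

For $0<p<V$, let $q(p)=\inf\{s:\int_0^sf\ge p\}$. The function $q$ is increasing and maps Lebesgue measure on $(0,V)$ to $f(s)\,ds$. Thus, for a.e.\ $p$, the point $q(p)$ belongs to $T$ and is a Lebesgue point of $f$. Differentiating $\int_0^{q(p)}f=p$ gives $f(q(p))\,q'(p)=1$ a.e. Set
\[
s_p=q\Bigl(\frac{V-p}2\Bigr),\qquad t_p=q\Bigl(\frac{V+p}2\Bigr),\qquad g(p)=(1-\ve)(t_p-s_p),\qquad \rho_p=\rho(s_p,t_p).
\]
Since $f\le1$, for $p<p'$ we have
\begin{equation}\label{e:speed}
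t_p-s_p\ge p,\qquad\min\{s_p-s_{p'},\,t_{p'}-t_p\}\ge\tfrac12(p'-p).
\end{equation}
By Lemma \ref{l:slice}, for a.e.\ $p$ we have $w(\rho_p)>0$ and
\[
g'(p)=\frac{1-\ve}2\Bigl(\frac1{f(s_p)}+\frac1{f(t_p)}\Bigr)\ge\frac{1-\ve}{w(\rho_p)}.
\]
By Lemma \ref{l:expand}, $g(p)\le\rho_p$. Therefore
\begin{equation}\label{e:deriv}
(W\circ g)'(p)\ge(1-\ve)\,\frac{w(g(p))}{w(\rho_p)}\ge1-\ve\quad\mbox{ for a.e. $p\in(0,V)$.}
\end{equation}
The function $W\circ g$ is nondecreasing, so its increments dominate the integrals of its derivative. It takes values in $[0,V_0]$.

Integrating \eqref{e:deriv} over $(V/2,V)$, we find that
\[
\int_{g(V/2)}^\infty w(h)\,dh\ge(1-\ve)\frac V2\gtrsim\frac r{\sqrt k}.
\]
As $w(h)\le e^{-kh^2/(8r^2)}$, this forces $g(V/2)\lesssim r/\sqrt k\lesssim V$. So there is an absolute constant $C_1\ge1$, independent of $\kappa$ and $\theta$, such that
\[
V/4\le t_p-s_p\le C_1V\quad\mbox{ for all }p\in J:=[V/4,V/2].
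\]
We now fix $\kappa=1/(16C_1)$. If $p<p'$ are in $J$ and both $(s_p,t_p)$ and $(s_{p'},t_{p'})$ are exceptional, then Lemma \ref{l:exc} and \eqref{e:speed} give $p'-p\le2\kappa C_1V=V/8$. Hence $(s_p,t_p)$ is not exceptional for a set of $p\in J$ of measure at least $V/8$.

For a.e.\ such $p$ we have $\rho_p\ge(1+a)g(p)$ and $g(p)\gtrsim r/\sqrt k$. The derivative of $\log(1-x)$ on $[0,1)$ is at most $-1$, and so
\[
\frac{w(g(p))}{w(\rho_p)}\ge\exp\Bigl(\frac{k\,(\rho_p^2-g(p)^2)}{8r^2}\Bigr)\ge1+8c_1a
\]
for some absolute $c_1\in(0,1)$. Integrating \eqref{e:deriv} over $(0,V)$ now yields $V_0\ge(1-\ve)(1+c_1a)V$.
\end{proof}

Let $E=K\times\R^k$, $x=(x_1,x_2)\in E$ and $r\le\frac12$. Since $(r^2-u^2)_+^{k/2}$ decreases in $u\ge 0$, Lemma \ref{l:lower} gives
\[
\mu(B(x,r))=\omega_k\int(r^2-|y-x_1|^2)_+^{k/2}\,d\nu(y)\ge(1-2\ve)\,\omega_k\int_0^r(r^2-u^2)^{k/2}\,du=\frac{1-2\ve}2\,\omega_dr^d.
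\]
By Lemmas \ref{l:reduce} and \ref{l:iso}, the set $E$ has locally finite $\HH^d$-measure, is purely $d$-unrectifiable, and satisfies
\[
\frac{\HH^d(E\cap B(x,r))}{\omega_d\,r^d}\ge\frac12\,(1-2\ve)(1-\ve)(1+c_1a).
\]
Since $\ve/a\to0$ as $\theta\to0$, the right hand side exceeds $\frac12$ for a small absolute value of $\theta$. This proves Theorem \ref{thmi}.

\section{Proof of Theorem \ref{thmii}}

In this section $\lambda=\frac{11}{10}$ and $\gamma=10^{-4}$. The parameter $\delta$ will be chosen at the end.

\subsection{A metric on the half-line}

For $j\in\Z$, let $m_j\in\{0,\dots,59\}$ be the residue of $j$ modulo $60$. Put $y_j=(1+\gamma/5)^j$ and $x_j=(5m_j+3)\gamma y_j$, and define
\[
u_j(y)=\Bigl(\gamma y_j-\max\bigl\{\tfrac1{10}(y_j-y),\,2(y-y_j)\bigr\}\Bigr)_+,\qquad v_j(x)=\bigl(2\gamma y_j-|x-x_j|\bigr)_+.
\]
For $0\le x\le y$, set
\[
P(x,y)=P(y,x)=y+\sup_j\min\{v_j(x),u_j(y)\}.
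\]
The function $y+u_j(y)$ has slopes $1$, $\lambda$ and $-1$, and $v_j$ is $1$-Lipschitz with $v_j(0)=0$. Hence $P$ is $\lambda$-Lipschitz in each variable, and $\max\{x,y\}\le P(x,y)\le x+y$. It follows that
\[
P(x,z)\le P(x,y)+\lambda|y-z|\quad\mbox{ and }\quad P(x,z)\le x+z\le P(x,y)+P(y,z).
\]
Therefore
\[
D_0(x,y)=\min\{\lambda|x-y|,\,P(x,y)\}
\]
is a metric on $[0,\infty)$, and $|x-y|\le D_0(x,y)\le\lambda|x-y|$. The point of the next lemma is that its first constant is smaller than its second.

\begin{lemma}\label{l:cap}
Let $r>0$. Then
\begin{align}
|\{x\in[0,y]:D_0(x,y)\le r\}|&\le(1-0.979\gamma)\,r&&\mbox{for all $y>0$,}\label{e:cap1}\\
|\{y\in[0,r]:D_0(x,y)\le r\}|&\ge(1-0.956\gamma)\,r&&\mbox{for all $x\in[0,\tfrac23r]$.}\label{e:cap2}
\end{align}
\end{lemma}

\begin{proof}
We begin with \eqref{e:cap1}. If $r<y$, then $P(x,y)>r$, and the set has measure at most $r/\lambda$. If $r\ge(1+0.98\gamma)y$, it has measure at most $y\le(1-0.979\gamma)r$.

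Suppose that $y\le r<(1+0.98\gamma)y$. Choose $j$ with $y\le y_j<(1+\gamma/5)y$, so that $u_j(y)\ge0.98\gamma y$. If $|x-x_j|\le\gamma y_j$, then $v_j(x)\ge\gamma y$ and $0<x<0.04y$. Thus both $P(x,y)$ and $\lambda(y-x)$ exceed $r$. So the set has measure at most $y-2\gamma y_j\le(1-2\gamma)r$.

To prove \eqref{e:cap2}, consider $y\in[0,r]$ with $D_0(x,y)>r$. Since $\lambda x\le r$, we have $y>x$. Hence there is $j$ with $v_j(x)>0$ and $y+u_j(y)>r$. In particular $u_j(y)>0$, so that $y>(1-10\gamma)y_j$ and
\begin{equation}\label{e:tent}
r<y+u_j(y)=(1+\gamma)y_j-\max\{\lambda(y_j-y),\,y-y_j\}.
\end{equation}
The index $j$ therefore satisfies
\begin{equation}\label{e:index}
(1-10\gamma)y_j<r<(1+\gamma)y_j,\qquad(5m_j+1)\gamma y_j<x<(5m_j+5)\gamma y_j.
\end{equation}

At most one index satisfies \eqref{e:index}. Indeed, suppose that $i\ne j$ both do. By the first condition, the ratios $y_i/y_j$ and $y_j/y_i$ are less than $1+12\gamma$. So $|i-j|<60$ and $m_i\ne m_j$, say $m_i<m_j$. Then
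\[
(5m_i+5)\,y_i\le5m_j(1+12\gamma)\,y_j<(5m_j+1)\,y_j,
\]
which contradicts the second condition.

Thus $j$ does not depend on $y$. Put $z=(1+\gamma)y_j-r$. From \eqref{e:tent} and $y\le r$ we get
\[
-z/\lambda<y-y_j\le\min\{z,\,\gamma y_j-z\}.
\]
This interval is longest when $z=\gamma y_j/2$, and its length is then $\frac{21}{22}\gamma y_j$. By \eqref{e:index}, this is less than $0.956\gamma r$.
\end{proof}

We glue two copies of $([0,\frac12],D_0)$ at the point $\frac12$. That is, for $x,y\in[0,1]$ we put $D(x,y)=D_0(\tau(x),\tau(y))$ if $x$ and $y$ are on the same side of $\frac12$, and
\[
D(x,y)=D_0(\tau(x),\tfrac12)+D_0(\tau(y),\tfrac12)
\]
otherwise. Then $D$ is a metric with $|x-y|\le D(x,y)\le\lambda|x-y|$. Since $P(x,y)\ge\max\{x,y\}$,
\begin{equation}\label{e:local}
D(x,y)=\lambda|x-y|\quad\mbox{ if }|x-y|\le\tau(x)/2.
\end{equation}
Further, every Borel set $S\subset[0,1]$ satisfies
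\begin{equation}\label{e:Dclique}
|S|\le(1-0.979\gamma)\diam_DS.
\end{equation}
To see this we may take $S$ compact. If $S$ lies on one side of $\frac12$, apply \eqref{e:cap1} with $y=\max_S\tau$. Otherwise apply it on each side, with $y=\frac12$ and with $r$ equal to the largest distance from $\frac12$ to a point of $S$ on that side. The sum of these two radii is at most $\diam_DS$.

\subsection{The Cantor set}

For $s\in I\in\II$, let $\hat s=c_I+\frac56(s-c_I)$. Define
\[
\rho(s,t)=D(\hat s,\hat t)\quad\mbox{ for separated $s,t\in T$.}
\]
Extend $\rho$ to all pairs of distinct points by self-similarity, and put $\rho(s,s)=0$.

\begin{lemma}\label{l:rho}
The function $\rho$ is a metric on $T$ and satisfies the assumptions of Lemma \ref{l:cells} with $b=0.956\gamma$. For every Borel set $S\subset T$,
\begin{equation}\label{e:rhoclique}
|S|\le\frac{1-0.979\gamma}{1-2\sqrt\delta}\,\diam_\rho S.
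\end{equation}
\end{lemma}

\begin{proof}
Let $s,t$ be separated. Then $|\hat s-\hat t|=\frac56|s-t|+\frac16\Delta$, and by \eqref{e:Delta},
\begin{equation}\label{e:rholow}
\rho(s,t)\ge|\hat s-\hat t|\ge\max\Bigl\{\tfrac{11}{12}|s-t|,\ \tfrac56|s-t|+\tfrac{1-\delta}6\,\ell(s)\Bigr\}.
\end{equation}
Since $|\hat s-s|\le\ell(s)/12$, we also have
\begin{equation}\label{e:rhoD}
|\rho(s,t)-D(s,t)|\le\tfrac1{10}(\ell(s)+\ell(t))\le\delta.
\end{equation}
Rescaling these two estimates, we obtain
\begin{equation}\label{e:inside}
\tfrac{11}{12}|s-s'|\le\rho(s,s')\le\lambda|s-s'|+\delta|I|\quad\mbox{ for $s,s'\in T\cap I$, $I\in\II$.}
\end{equation}
Condition (a) of Lemma \ref{l:cells} follows from \eqref{e:rhoD}, \eqref{e:inside} and \eqref{e:local}. Condition (b) follows from \eqref{e:rholow}, and (c) from \eqref{e:cap2}.

To check the triangle inequality, we may assume by self-similarity that the three points do not lie in a single $I\in\II$. If they are pairwise separated, we use the triangle inequality for $D$. Otherwise $s,s'\in I$ and $t\notin I$, say. By \eqref{e:inside},
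\[
|\rho(s,t)-\rho(s',t)|\le\tfrac56\lambda|s-s'|=\tfrac{11}{12}|s-s'|\le\rho(s,s').
\]
By \eqref{e:rholow} and \eqref{e:inside}, and since $\lambda-\frac56=\frac4{15}$,
\[
\rho(s,t)+\rho(s',t)\ge\tfrac56|s-s'|+\tfrac{1-\delta}3|I|\ge\lambda|s-s'|+\delta|I|\ge\rho(s,s').
\]

To prove \eqref{e:rhoclique}, we may assume that $S$ meets at least two intervals of $\II$. Let $h$ be its Euclidean diameter.

Suppose first that $\tau\le h/\sqrt\delta$ on $S$. Then $\ell\le\sqrt\delta\,h$ on $S$. So $D(s,t)\le\rho(s,t)+2\sqrt\delta\,h$ for all $s,t\in S$: for separated points this follows from \eqref{e:rhoD}, and for the others from $D(s,t)\le\lambda\ell(s)$. As $h\le\diam_DS$, we get $(1-2\sqrt\delta)\diam_DS\le\diam_\rho S$, and \eqref{e:Dclique} applies.

Suppose now that $\tau>h/\sqrt\delta$ at some point of $S$. For separated $s,t\in S$, the points $\hat s,\hat t$ then satisfy the condition in \eqref{e:local}. Hence $\rho(s,t)=\lambda|\hat s-\hat t|\ge\frac{121}{120}|s-t|$. The supremum of $|s-t|$ over such pairs is $h$, and so $|S|\le h\le\frac{120}{121}\diam_\rho S$.
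\end{proof}

\subsection{The embedding}

By Lemma \ref{l:cells}, the bounded space $(T,\rho)$ is uniformly disconnected. By \eqref{e:balls} it is doubling, that is, every ball is covered by a bounded number of balls of half the radius.

\begin{lemma}\label{l:embed}
Let $(X,\rho)$ be a bounded, doubling, uniformly disconnected metric space, and let $\eta>0$. There are $N$ and $F:X\to\R^N$ such that
\[
(1-\eta)\rho(x,y)\le\|F(x)-F(y)\|_\infty\le(1+\eta)\rho(x,y)\quad\mbox{ for all $x,y\in X$.}
\]
\end{lemma}

\begin{proof}
Assume that $\diam X\le1$, and let $L$ be the constant of uniform disconnectedness. For $k\ge0$, put two points in the same {\it $k$-class} if they are joined by a chain with steps at most $2^{-k}$. A $k$-class has diameter at most $L2^{-k}$, and points in different $k$-classes are more than $2^{-k}$ apart. Choose a point in each $k$-class, and let $\pi_k(x)$ be the one chosen in the class of $x$.

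Fix a large integer $M$. By the doubling property, each $k$-class $A$ splits into at most $N_0$ classes of level $k+M$, with $N_0$ independent of $k$ and $A$. List their chosen points as $z^A_1,\dots,z^A_{N_0}$, with repetitions if needed. For $x\in A$, let $F_k(x)\in[0,2^{-k}]^{N_0}$ have the coordinates
\[
\frac1M\sum_{m=M+1}^{2M}\bigl(2^{-k}-\rho(\pi_{k+m}(x),z_i^A)\bigr)_+,\qquad1\le i\le N_0.
\]

Fix $x\ne y$, and put $r=\rho(x,y)$ and $d_k=\|F_k(x)-F_k(y)\|_\infty$. Let $j$ be the largest integer such that $x$ and $y$ are in the same $j$-class. Then $2^{-j-1}<r\le L2^{-j}$. If $k>j$, we have $d_k\le2^{-k}\le r$. If $k\le j$, the terms with $k+m\le j$ agree for $x$ and $y$, and the others differ by at most $r+2L2^{-k-m}$. Consequently,
\[
d_k\le(1+4L/M)\,r\quad\mbox{for all $k$,}\qquad d_k=0\quad\mbox{for $k\le j-2M$.}
\]
Next take $k$ with $2^{-k-1}<r\le2^{-k}$. If $M$ is large in terms of $L$, then $j-2M<k\le j$. The coordinate for which $z_i^A=\pi_{k+M}(x)$ shows that, for this $k$,
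\[
d_k\ge r-3L2^{-k-M}\ge(1-6L2^{-M})\,r.
\]

Let $F=(G_1,\dots,G_{4M})$, where $G_n$ is the sum of the $F_k$ with $k\equiv n$ modulo $4M$. Each $G_n$ involves at most one index $k\in(j-2M,j+2M]$. The other indices contribute at most $\sum_{k>j+2M}2^{-k}\le2^{1-2M}r$ to $\|G_n(x)-G_n(y)\|_\infty$. The lemma follows by taking $M$ large.
\end{proof}

Since $(1-0.956\gamma)/(1-0.979\gamma)>1+2.3\cdot10^{-6}$, we can fix $\delta$ and $\eta$ so small that
\[
A=\frac{1-0.979\gamma}{(1-2\sqrt\delta)(1-\eta)}\quad\mbox{ and }\quad A'=\frac{1-0.956\gamma-\delta}{(1+\eta)^2}
\]
satisfy $A'/A\ge1+2\cdot10^{-6}$. Apply Lemma \ref{l:embed} to $(T,\rho)$, and choose $p_0\ge 2$ with $N^{1/p_0}\le1+\eta$. Let $E$ be the closure of $F(T)$, and let $\nu$ be the image under $F$ of Lebesgue measure on $T$. In $\ell_p^N$ with $p\ge p_0$, the estimates \eqref{e:rhoclique} and \eqref{e:balls} give
\[
\nu(S)\le A\diam S,\qquad\nu(B(x,r))\ge A'r,
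\]
for all compact $S$, all $x\in E$ and all $r\le\frac12$. The set $E$ is compact and uniformly disconnected. Theorem \ref{thmii} now follows from Lemma \ref{l:reduce} with $k=0$.

\section{Proof of Theorem \ref{thmiii}}

Let $\Omega$ be the set of sequences $\xi=(\xi_j)_{j\ge1}$ of zeros and ones, with the uniform product probability $\mathbb P$. Put
\[
\|\xi-\xi'\|^2=\sum_{j\ge1}4^{-j}|\xi_j-\xi_j'|,\qquad Z(x)=\int e^{-x\|\xi-\xi'\|^2}\,d\mathbb P(\xi')=\prod_{j\ge1}\frac{1+e^{-4^{-j}x}}2.
\]

\begin{lemma}\label{l:tensor}
Let $x>0$. If $f\ge0$ is Borel and $f(\xi)f(\xi')\le e^{-x\|\xi-\xi'\|^2}$ for all $\xi,\xi'\in\Omega$, then $\int f\,d\mathbb P\le Z(x)$.
\end{lemma}

\begin{proof}
Suppose that nonnegative numbers satisfy $f_0g_0,\,f_1g_1\le1$ and $f_0g_1,\,f_1g_0\le q$. Then
\[
f_0g_0+f_1g_1\le1+f_0g_0f_1g_1\le1+q^2,
\]
and so
\begin{equation}\label{e:two}
\frac{f_0+f_1}2\cdot\frac{g_0+g_1}2\le\Bigl(\frac{1+q}2\Bigr)^2.
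\end{equation}
Let $q_j=e^{-4^{-j}x}$, and let $f^{(n)}$ be the average of $f$ over the coordinates $j>n$. Fix $J$. For $0\le n\le J$ we claim that
\[
f^{(n)}(\xi)\,f^{(n)}(\xi')\le\prod_{j\le n}q_j^{|\xi_j-\xi_j'|}\prod_{n<j\le J}\Bigl(\frac{1+q_j}2\Bigr)^2.
\]
For $n=J$ this follows by averaging the hypothesis. To pass from $n$ to $n-1$, fix the first $n-1$ coordinates of $\xi$ and $\xi'$ and apply \eqref{e:two}, after normalizing, in the $n$-th coordinate. Now take $n=0$ and let $J\to\infty$.
\end{proof}

\begin{lemma}\label{l:osc}
The lower and upper limits $z_-$ and $z_+$ of $\sqrt x\,Z(x)$ as $x\to\infty$ are positive and finite, and $\log(z_+/z_-)<0.0067$.
\end{lemma}

\begin{proof}
Let $G(y)=\log\bigl(e^{y/2}Z(e^y)\bigr)$ and $u(y)=e^y/(1+\exp(e^y))$. Then
\[
G'(y)=\frac12-\sum_{j\ge1}u(y-j\log4).
\]
Extending the sum to all $j\in\Z$ changes $G'$ by a function which is integrable at $+\infty$. The Schwartz function $u$ has Fourier transform
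\[
\widehat u(t)=\int_0^\infty\frac{x^{it}}{1+e^x}\,dx=\Gamma(1+it)\sum_{n\ge1}\frac{(-1)^{n-1}}{n^{1+it}}.
\]
In particular $\widehat u(0)=\log2$, so the extended sum is periodic with mean $\frac12$. Hence $G$ is a periodic function plus $o(1)$ as $y\to\infty$. By Poisson summation, the $m$-th Fourier coefficient of this periodic function has modulus $|\widehat u(m\pi/\log2)|/(2\pi|m|)$ for $m\ne0$. Thus
\begin{equation}\label{e:osc}
\log\frac{z_+}{z_-}\le\frac2\pi\sum_{m\ge1}\frac{|\widehat u(m\pi/\log2)|}m.
\end{equation}
Grouping the terms with $n\ge3$ in pairs, we see that the alternating series has modulus at most $\frac32+(\log2-\frac12)|1+it|$. Therefore
\[
|\widehat u(t)|\le\Bigl(\frac{\pi t}{\sinh\pi t}\Bigr)^{1/2}\Bigl(\frac32+\frac{|1+it|}5\Bigr).
\]
For $t=\pi/\log2$ the two factors are less than $0.00432$ and $2.43$. So the first term of the sum in \eqref{e:osc} is less than $0.0105$. The remaining terms add up to less than $10^{-5}$, and the lemma follows.
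\end{proof}

Let $e_0,\dots,e_{15}$ be the standard basis of $\R^{16}$, and put $\Phi(\xi)=\sum_j2^{-j}\xi_j\,e_{j\bmod16}$. In each coordinate of $\Phi(\xi)-\Phi(\xi')$, the terms after the first nonzero one add up in modulus to at most $2^{-15}$ times that term. So, with $\eta=2^{-14}$,
\begin{equation}\label{e:Phi}
(1-\eta)\|\xi-\xi'\|\le|\Phi(\xi)-\Phi(\xi')|\le(1+\eta)\|\xi-\xi'\|.
\end{equation}
These distances are comparable to $2^{-j}$, where $j$ is the first index with $\xi_j\ne\xi'_j$. Hence $K=\Phi(\Omega)$ is compact and uniformly disconnected, and the image $\nu$ of $\mathbb P$ is $1$-AD-regular.

Let $k=d-1$, $E=K\times\R^k\subset\R^{d+15}$ and $\mu=\nu\times\LL^k$. Below, $o(1)$ tends to zero as $k\to\infty$, uniformly for $0<r\le1$.

Let $S$ be compact, with diameter $2r$. By Lemma \ref{l:slice} and \eqref{e:Phi}, the function $f_S\circ\Phi$ satisfies the hypothesis of Lemma \ref{l:tensor} with $x=x_0:=(1-\eta)^2k/(4r^2)$. Therefore
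\begin{equation}\label{e:up3}
\mu(S)\le\omega_kr^kZ(x_0)\le\Bigl(\frac{2z_+}{1-\eta}+o(1)\Bigr)\frac{\omega_kr^d}{\sqrt k}.
\end{equation}

To estimate balls, we use the inequality
\[
(1-s)_+^{k/2}\ge e^{-(1+\eta)ks/2}-e^{-\eta k/8}\,e^{-ks/4},\qquad s\ge0.
\]
For $s\le\eta/2$ it follows from $1-s\ge e^{-(1+\eta)s}$, and for larger $s$ the right hand side is negative. Given $x=(x_1,x_2)\in E$, take $s=|y-x_1|^2/r^2$ and integrate in $y$ with respect to $\nu$. By \eqref{e:Phi},
\begin{equation}\label{e:low3}
\begin{aligned}
\mu(B(x,r))&\ge\omega_kr^k\Bigl[Z\Bigl(\frac{(1+\eta)^3k}{2r^2}\Bigr)-e^{-\eta k/8}Z(x_0)\Bigr]\\
&\ge\Bigl(\frac{\sqrt2\,z_-}{(1+\eta)^{3/2}}-o(1)\Bigr)\frac{\omega_kr^d}{\sqrt k}.
\end{aligned}
\end{equation}
By Lemma \ref{l:reduce}, the set $E$ is purely $d$-unrectifiable. The same lemma, together with \eqref{e:up3}, \eqref{e:low3} and Lemma \ref{l:osc}, shows that for large $d$ and all $x\in E$,
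\[
\Theta^d_*(E,x)\ge\frac{1-\eta}{(1+\eta)^{3/2}}\cdot\frac{e^{-0.0067}}{\sqrt2}-o(1)>0.702.
\]
The compact set $K\times[0,1]^k$ has positive and finite $\HH^d$-measure and satisfies the same bound almost everywhere. This proves Theorem \ref{thmiii}.

\end{document}
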